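\documentclass[a4paper,10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=2.8cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{question}{Question}
\newcommand{\Z}{\mathbb Z}
\renewcommand{\P}{\mathbf P}
\newcommand{\E}{\mathbf E}
\newcommand{\1}{\mathbf 1}
\newcommand{\pc}{\mathrm{p_c}}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\nlr}{\nleftrightarrow}
\newcommand{\cS}{\mathcal S}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}

\title{Polynomial locality of percolation for Cayley graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
If two Cayley graphs with $\pc<1$ have the same ball of radius $r$, we show
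that their critical probabilities differ by at most $Cr^{-c}$, where $C$ and
$c$ are absolute constants. This gives a polynomial rate in the locality
theorem of Martineau and Tassion for abelian groups, and the result holds for
all unimodular transitive graphs. The proof rests on a triangle inequality for
the probability of seeing two distinct large clusters, and on a renormalization
of this probability.
\end{abstract}

\section{Introduction}

The critical probability of a transitive graph is defined through an event at
infinity. Schramm conjectured that a large ball nevertheless determines it
approximately \cite{bnp}. Martineau and Tassion \cite{mt} confirmed this for
Cayley graphs of abelian groups, and Easo and Hutchcroft \cite{eh} later settled
the whole conjecture. These theorems assert that $\pc$ is continuous. Here we
obtain a polynomial modulus of continuity. Two features of the argument may be
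useful elsewhere.
\begin{itemize}
\item The probability that two vertices lie in distinct large clusters, divided
by the probabilities that each lies in a large cluster, satisfies a triangle
inequality up to an absolute constant. This holds on every graph, however rare
large clusters are.
\item We renormalize the number of places where two large clusters come close.
We never steer a cluster in a prescribed direction, so we need no symmetry
beyond transitivity.
\end{itemize}

\subsection{The quantitative locality question}

Our infinite graphs are connected, locally finite and vertex-transitive. We
write $B(x,r)$ for a ball, and $B(r)$ when the centre is a fixed vertex $o$.
Under $\P_p$, edges are open independently with probability $p$, and $\cC_x$ is
the open cluster of $x$. A transitive graph is \textbf{unimodular} if it
satisfies the mass-transport principle; Cayley graphs and amenable transitive
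graphs do. See \cite{lp} for background.

\begin{question}\label{q:rate}
Two transitive graphs with $\pc<1$ have isomorphic rooted balls of radius $r$.
How far apart can their critical probabilities be?
\end{question}

A power of $r$ is the natural answer. For the related problem of slabs,
$\pc(\Z^{d-1}\times\{0,\dots,r\})-\pc(\Z^d)$ is at least of order $r^{-2}$ in
high dimension \cite{ghl}.

\subsection{Earlier results}

The slab theorem of Grimmett and Marstrand \cite{gm} was the first locality
statement. Duminil-Copin, Kozma and Tassion \cite{dkt} made it quantitative,
with rate $(\log r)^{-1/2}$. Between \cite{mt} and \cite{eh}, locality was proved
for uniform exponential growth \cite{hut} and for polynomial growth \cite{cmt}.
The main theorems of \cite{mt,hut,cmt,eh} are stated without a rate.

Three recent papers are closest to our method. Feng \cite{feng} proves that the
critical one-arm probability of the hypercubic lattice decays polynomially. He
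compares a cluster with a randomly selected open path, and he works at scales
where a connection probability is almost constant. We use both ideas, but not
his renormalization, which relies on lattice symmetries. Wu and Yang \cite{wy}
prove a triangle inequality for pairs of clusters when the middle set meets a
large cluster with high probability, and conclude by counting pairs. We adapt
their induction in Lemma~\ref{lem:attach} and their count in
Proposition~\ref{prop:step}. The two-copy argument in Lemma~\ref{lem:erase} is
due to Gladkov \cite{gla}. Lower bounds on the number of contacts between
clusters also drive the supercritical sharpness theorem of \cite{derst}.

\subsection{Main result}

\begin{thm}\label{thm:main}
There are absolute constants $C,c>0$ with the following property. If $G$ and
$G'$ are unimodular transitive graphs with $\pc<1$ whose rooted balls of radius
$r\ge1$ are isomorphic, then
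\[
|\pc(G)-\pc(G')|\le Cr^{-c}.
\]
\end{thm}

The constants do not depend on the degree. The theorem follows from a
finite-size criterion.

\begin{thm}\label{thm:crit}
There are absolute constants $\alpha>0$ and $r_\star$ such that, for every
unimodular transitive graph with $\pc<1$, every $p$ and every integer
$r\ge r_\star$,
\[
\P_p[|\cC_o|\ge r]\ge r^{-\alpha}\quad\Longrightarrow\quad \pc\le p+r^{-\alpha}.
\]
\end{thm}

Let $\Sigma$ be any finite generating set of $\Z^d$, $d\ge2$, and let $G$ be the
associated Cayley graph.
\begin{description}
\item[Example 1:] If a subgroup $\Gamma$ of corank at least $2$ meets $B(2r+1)$
only at $0$, then $|\pc(G/\Gamma)-\pc(G)|\le Cr^{-c}$.
\item[Example 2:] The Cayley graph with generators $\Sigma\cup n\Sigma$ has
critical probability $\pc(G\times G)+O(n^{-c})$.
\item[Example 3:] The same rate holds for nilpotent groups, the case asked about
in \cite[Question~2]{mt}, and for groups of intermediate growth.
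\end{description}

\subsection{Questions}

We use the mass-transport principle, so Question~\ref{q:rate} is answered only
for unimodular graphs. Our exponent is very small, and we do not know the best
one.

\begin{question}
Does Theorem~\ref{thm:main} hold for nonunimodular graphs? What is the optimal
exponent?
\end{question}

Our proof increases $p$ slightly, so it does not settle the following.

\begin{question}
Is $\P_{\pc}[|\cC_o|\ge r]\le Cr^{-c}$ on every transitive graph with $\pc<1$?
\end{question}

\subsection{Organization of the paper}

Section~\ref{sec:pairs} reduces both theorems to Lemmas~\ref{lem:tri}
and~\ref{lem:low}. The first concerns arbitrary finite graphs and is proved in
Section~\ref{sec:tri}. The second is the renormalization step and is proved in
Section~\ref{sec:low}. Unless stated otherwise, $C$ and $c$ denote absolute
positive constants that may change from line to line.

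\section{Pairs of clusters and locality}\label{sec:pairs}

In this section, $G$ is unimodular and transitive, with $\pc<1$.

\subsection{Growth of balls}

\begin{thm}[Tessera and Tointon \cite{tt}]
For each integer $d\ge1$, there are $\varepsilon_d,C_d>0$ such that the following
holds. If a transitive graph satisfies $|B(r)|\le\varepsilon_dr^{d+1}|B(1)|$ for
some integer $r\ge1$, then $|B(m)|\le C_d(m/r)^d|B(r)|$ for all $m\ge r$.
\end{thm}

Apply this with $d=1$ to the graph that joins vertices of $G$ at distance at
most $s$. Linear growth would force $\pc=1$, so
\begin{equation}\label{eq:quad}
|B(ts)|\ge ct^2|B(s)|\qquad(s,t\ge1).
\end{equation}
Next, suppose that $|B(\rho)|\le\rho^d$ for an integer $\rho\ge\rho_0(d)$, with
$\rho_0(d)$ large. The theorem gives $|B(m)|\le C_dm^d$ for $m\ge\rho$. It then
applies at every $m\ge\rho$, and
\begin{equation}\label{eq:doub}
|B(ts)|\le C'_d\,t^d|B(s)|\qquad(s\ge\rho,\ t\ge1).
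\end{equation}

\subsection{Pairs of marked clusters}

A \textbf{network} is a finite graph with weights $q_e\in[0,1]$ and a set $T$ of
\textbf{targets}. Edges are open independently, $e$ with probability $q_e$. A
cluster is \textbf{marked} if it meets $T$. Put $u(A)=\P[A\lr T]$, and let
$h(A,B)$ be the expected number of ordered pairs $(X,X')$ of distinct marked
clusters such that $X$ meets $A$ and $X'$ meets $B$. We write $x$ for $\{x\}$.

\begin{lemma}\label{lem:tri}
The following statements hold in every network.
\begin{enumerate}[(a)]
\item For all vertices $x,y,z$,
\[
u(y)\,h(x,z)\le C\,\big[u(x)\,h(y,z)+u(z)\,h(x,y)\big].
\]
\item Let $\varepsilon\in(0,1]$ and $\delta=(1-2^{-\varepsilon})^{11}$. If
$K_0=\{x\}$, $K_j=\{z\}$ and $u(K_i)\ge1-\delta$ for $0<i<j$, then
$h(x,z)\le2j^\varepsilon\sum_{i<j}h(K_i,K_{i+1})$.
\end{enumerate}
\end{lemma}

On $G$, declare each vertex green independently with probability
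$1-e^{-\lambda}$, and call a cluster marked if it contains a green vertex. This
amounts to joining each vertex to its own target by a pendant edge, so
Lemma~\ref{lem:tri} extends to $G$ by exhaustion. Put $\theta=u(o)$, and let
$h_1$ be the maximum of $h(x,y)$ over neighbours $x,y$. Repeated bisection of a
geodesic gives an absolute constant $\kappa\ge1$ such that
\begin{equation}\label{eq:poly}
h(x,z)\le(2r)^\kappa h_1\qquad\text{whenever }\mathrm{dist}(x,z)\le r,\ r\ge1.
\end{equation}
From now on we fix
\[
b=\frac1{20(\kappa+2)},\qquad d=\Big\lceil\frac{8\kappa}b\Big\rceil,\qquad
\chi=\frac1{4d+2},\qquad \varepsilon=\frac\chi d,\qquad
\delta=(1-2^{-\varepsilon})^{11}.
\]

The next lemma is an averaged form of the estimates of \cite{akn,hut}.

\begin{lemma}\label{lem:akn}
We have $\int_0^{\pc}h_1\,dp\le2\lambda$.
\end{lemma}
\begin{proof}
Let $f(k)=1-e^{-\lambda k}$. The function
$\varphi(p)=\E_p[f(|\cC_o|)/|\cC_o|]$ is nonincreasing and lies in $[0,\lambda]$.
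Merging clusters of sizes $k$ and $l$ lowers the sum of $f(|\cC_x|)/|\cC_x|$ over
their vertices by $f(k)+f(l)-f(k+l)=f(k)f(l)$. This is the probability that both
are marked. Russo's formula and mass transport give
$-\varphi'(p)\ge\frac12\sum_{y\sim o}h(o,y)\ge h_1/2$ for almost every $p<\pc$.
\end{proof}

When balls grow fast, \eqref{eq:poly} is all we need. Slow growth requires a
finer estimate.

\begin{lemma}\label{lem:low}
There are absolute constants $a,\beta\in(0,\frac1{2\kappa})$ such that the
following holds for $n$ large. Let $p<\pc$ and $\lambda=(\log n)/n$. Assume that
$|B(\rho)|\le\rho^d$ for some integer $\rho\in[\rho_0(d),n^a]$, that
$\theta\ge n^{-a}$, and that $h_1\le n^{-1+a}$. Then there is $r$ such that
$|B(r)|\ge n^{1+\beta}$ and $h(x,z)\le n^{-\beta}$ for all $x,z\in B(r)$.
\end{lemma}

Here and below, ``large'' means larger than an absolute constant.

\subsection{Proof of Theorems~\ref{thm:main} and~\ref{thm:crit}}

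\begin{prop}\label{prop:step}
There is an absolute constant $c_0>0$ such that the following holds for $n$
large. Let $p+n^{-c_0}<\pc$, and assume one of these conditions:
\begin{enumerate}[(i)]
\item $|B(\rho)|\le\rho^d$ for some integer $\rho\in[\rho_0(d),n^a]$;
\item $|B(n^{1/(2\kappa)})|\ge n^2$;
\item some set $K$ of cardinality and diameter at most $n^b$ meets a cluster of
size at least $n$ with $\P_p$-probability at least $1-\delta/2$.
\end{enumerate}
Then $\P_{p'}[n\le|\cC_o|<n^{1+c_0}]\le n^{-c_0}$ for some
$p'\in[p,p+n^{-c_0}]$.
\end{prop}

\begin{proof}
Take $\lambda=(\log n)/n$, so that a cluster of size at least $n$ is unmarked
with probability at most $1/n$. By Lemma~\ref{lem:akn}, we can choose $p'$ with
$h_1\le n^{-1+2c_0}$. Let $\beta'=\min(\beta,1/10)$ and
$c_0=\min(a/2,\beta'/4,1/200)$. We look for $r$ such that
$|B(r)|\ge n^{1+\beta'}$ and $h(x,z)\le n^{-\beta'}$ on $B(r)$.

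In case (i), either $\P_{p'}[|\cC_o|\ge n]\le n^{-c_0}$ and we are done, or
Lemma~\ref{lem:low} provides $r$. In case (ii), take $r=n^{1/(2\kappa)}$ and use
\eqref{eq:poly}. In case (iii), take $r=n^{2/3}$, which is large enough by
\eqref{eq:quad}. Place a copy of $K$ at each inner vertex of a geodesic from $x$
to $z$. Lemma~\ref{lem:tri}(b) and \eqref{eq:poly} give
$h(x,z)\le Cr^{5/4}n^{(\kappa+2)b}h_1\le n^{-1/10}$.

Let $Y$ be the proportion of $x\in B(r)$ with $n\le|\cC_x|<n^{1+c_0}$. Sort pairs
of such vertices according to whether they share a cluster. We obtain
\[
\E[Y]^2\le\E[Y^2]\le\frac{n^{1+c_0}}{|B(r)|}+n^{-\beta'}+\frac2n\le n^{-2c_0}.
\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:crit}]
Take $\alpha=ac_0/4$ and $r$ large. Suppose that
$\P_p[|\cC_o|\ge r]\ge r^{-\alpha}$ and $p+r^{-\alpha}<\pc$. Let
$\rho=\lfloor r^a\rfloor$. Put $n_0=r$ if $|B(\rho)|\le\rho^d$, and
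$n_0=\rho^{2\kappa}$ otherwise. In both cases $r^a\le n_0\le r$. Let
$n_{k+1}=n_k^{1+c_0}$, so that $\sum_kn_k^{-c_0}\le2r^{-4\alpha}$.

Starting from $p_0=p$, we use Proposition~\ref{prop:step} to choose
$p_{k+1}\in[p_k,p_k+n_k^{-c_0}]$ such that
$\P_{p_{k+1}}[n_k\le|\cC_o|<n_{k+1}]\le n_k^{-c_0}$. Once $p_k$ is constructed,
the monotone coupling gives
\begin{equation}\label{eq:couple}
\P\big[|\cC_o|\ge n_0\text{ at }p,\ |\cC_o|<n_k\text{ at }p_k\big]
\le2r^{-4\alpha}.
\end{equation}
We check that the proposition applies at each step. If $|B(\rho)|\le\rho^d$,
condition (i) always holds. Otherwise, condition (ii) holds as long as
$n_k\le n_0^{2/b}$. For larger $n_k$, let $K$ consist of
$\lceil r^{2\alpha}\rceil$ vertices spaced $\lceil3n_0\rceil$ apart on a
geodesic. Its cardinality and diameter are at most $n_0^2\le n_k^b$. The events
$\{|\cC_x|\ge n_0\}$, $x\in K$, are independent and have probability at least
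$r^{-\alpha}$ at $p$. By \eqref{eq:couple}, condition (iii) holds at $p_k$.

All the $p_k$ are at most $p+r^{-\alpha}$. By \eqref{eq:couple}, the cluster of
$o$ is infinite at this parameter with probability at least
$r^{-\alpha}-2r^{-4\alpha}>0$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $r\ge r_\star$ and that $p=\pc(G)+r^{-\alpha}<1$. The
mean-field bound $\P_p[|\cC_o|=\infty]\ge p-\pc$ of \cite{dct} gives
$\P_p[|\cC_o|\ge r]\ge r^{-\alpha}$ on $G$. This probability is determined by the
ball of radius $r$, so it is the same on $G'$. Theorem~\ref{thm:crit} gives
$\pc(G')\le\pc(G)+2r^{-\alpha}$, and we conclude by symmetry.
\end{proof}

\section{Proof of Lemma~\ref{lem:tri}}\label{sec:tri}

Throughout this section we work in a fixed network. We write $\P_q$ when the
weights need to be specified.

\subsection{Setting and notation}

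\paragraph{Reduction to degree three.}
Replace each vertex by a path of edges of weight one, and attach its former
edges to distinct vertices of this path. Attach to the path a leaf that
represents the vertex and, if the vertex was a target, a second leaf that
becomes the target. These new edges also have weight one, and $u$ and $h$ are
unchanged. We may thus assume that degrees are at most three, that $T$ consists
of leaves, and that the arguments of $u$ and $h$ consist of other leaves.

\paragraph{Percolation toolbox.}
We use the Harris and BK inequalities, and write $\circ$ for disjoint
occurrence. Let $\nu(A)$ be the maximum, over subgraphs, of the expected number
of marked clusters meeting $A$. Then $\nu$ is subadditive, $\nu(x)=u(x)$, and
$\nu(A)\le u(A)/(1-u(A))$ by the BK inequality.

\paragraph{Explorations.}
A \textbf{step} replaces a weight $q_e\in(0,1)$ by a number $q'\in(q_e,1]$ with
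probability $q_e/q'$, and by $0$ otherwise. Along any adapted sequence of steps,
$\E_q[f]$ is a martingale for every function $f$ of the configuration.

Let $\cE$ be an increasing event. We \textbf{explore from $K$ up to level $t$}
for $\cE$ as follows. Let $R$ be the set of vertices currently joined to $K$ by
edges of weight one. While $\P_q[\cE]<t$ and some edge leaving $R$ has positive
weight, make a step at such an edge, with the largest $q'$ that keeps
$\P_q[\cE]\le t$. If $\P_q[\cE]\le t$ initially, the process ends either exactly
at level $t$, or \textbf{exhausted}: below level $t$, with every edge leaving
$R$ of weight zero.

\subsection{Skeletons}

Let $y$ be a leaf and $A$ a set of other leaves. On $\{y\lr A\}$,
\textbf{select} an open path $\Gamma$ from $y$ to $A$ as follows. At each step,
choose uniformly among the open edges through which $A$ can be reached without
returning to the current path. Let $b_\gamma$ be the number of clusters that
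meet $\gamma$ but not $A$ once the edges of $\gamma$ are removed. Feng
\cite[Lemma~1]{feng} observed that
\begin{equation}\label{eq:select}
\P[\Gamma=\gamma\mid\omega]=\1\{\gamma\text{ is open}\}\,2^{b_\gamma-|\gamma|}.
\end{equation}
Indeed, after the removal, the vertices of $\gamma$ have degree at most one. The
walk has two choices at a vertex exactly when the cluster of this vertex
contains a later vertex of $\gamma$ or meets $A$. It has a single choice at
exactly $b_\gamma$ of its $|\gamma|$ steps.

Order $T$. For each pair $(X,X')$ counted by $h(A,B)$, let $t$ and $t'$ be the
first targets of $X$ and $X'$. Select independently a path $\gamma$ from $t$ to
$A$ and a path $\gamma'$ from $t'$ to $B$. We call $S=(\gamma,\gamma')$ a
\textbf{skeleton}, and let $\cS$ be the union of $T$ and the vertex set of $S$.

For a fixed $S$, declare its edges open, let $X$ and $X'$ be the clusters of
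$\gamma$ and $\gamma'$, and put
\[
W=2^{b_\gamma+b_{\gamma'}}\,\1\{X\ne X',\text{ and }t,t'
\text{ are the first targets of }X,X'\}.
\]
This is a decreasing function of the other edges. \emph{In every expectation
that contains $W$, the edges of $S$ are declared open.} Let
$\mu_S=2^{-|\gamma|-|\gamma'|}\prod_{e\in S}q_e$. By \eqref{eq:select}, for any
nonnegative function $f$,
\begin{equation}\label{eq:skel}
\E\sum_{(X,X')}f(S,\omega)=\sum_S\mu_S\,\E[W f(S,\omega)].
\end{equation}
In particular $h(A,B)=\sum_Sh_S$, where $h_S=\mu_S\E[W]$.

Suppose that $q'$ differs from $q$ only on edges having an endpoint joined to
$K$ by edges of $q'$-weight one. Then
\begin{equation}\label{eq:dom}
\E_{q'}[W]\ge\P_{q'}[K\nlr\cS]\;\E_q[W].
\end{equation}
To see this, condition on the clusters of $K$. If they avoid $\cS$, closing all
the edges that touch them does not change $W$. The other edges have their
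original weights, and $W$ is decreasing.

\subsection{Attaching a set to a skeleton}

The second case of the next lemma extends the path comparison of \cite{feng} to
subgraphs, with a worse exponent. The proof adapts that of \cite[Lemma~2.1]{wy}.

\begin{lemma}\label{lem:attach}
Let $S$ be a skeleton and $K$ a set of vertices. Let $\cE$ be the sure event, or
an event of the form ``$X$ meets $K_1$ and another marked cluster meets $K_2$''.
Then
\begin{equation}\label{eq:attach}
\E\big[W\1_\cE\1_{K\nlr\cS}\big]\le\P[K\nlr\cS]^{1/11}\,\E[W\1_\cE].
\end{equation}
The inequality also holds in the following case: $S$ is a single path $\gamma$
of a subgraph $H$, $W=2^{b_\gamma}$ is computed in $H$, $\cS$ is the vertex set
of $\gamma$, $\cE$ is sure, and $K\nlr\cS$ refers to the whole network.
\end{lemma}

\begin{proof}
Give weight one to the edges of $S$, and write $V=\{K\nlr\cS\}$. Let $F$ be the
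union of the marked clusters other than $X$ and $X'$. In the second case,
clusters are taken in $H$ and $X'=F=\emptyset$.

A \emph{colouring} declares some of the clusters counted by $b_\gamma$ or
$b_{\gamma'}$ to be blue. We identify it with the set of blue vertices of $S$.
When $W>0$, there are $W$ colourings. Let $U_0$ be the union of the blue
clusters, and put
\[
U_1=X\cup X',\qquad U_2=X'\cup F\cup U_0,\qquad U_3=X\cup F\cup U_0.
\]
These sets have the following property.
\begin{itemize}
\item[$(*)$] Let $W\1_\cE>0$ and $i\in\{1,2,3\}$. Opening an edge with no
endpoint in $U_i$ keeps $W\1_\cE>0$, keeps the colouring valid, and leaves $U_i$
unchanged.
\end{itemize}
For $i=1$, the edge does not touch $X\cup X'$. For $i=2$, it can only join
non-blue parts of $X$ and unmarked clusters. The case $i=3$ is symmetric.

Consider any family of edges $f$ of weight zero, each having an endpoint joined
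to $K$ by edges of weight one, and any numbers $c_f\in(0,1]$. Let $w(U)$ be the
product of the $c_f$ over those $f$ that touch $U$. Define
\[
J=\1_V\1_\cE\,W\,w(X\cup X'\cup F),\qquad
M=\frac{\1\{W\1_\cE>0\}}3\sum_{\text{colourings}}\ \sum_{i=1}^3w(U_i)^{6/5}.
\]
We prove that $\E J\le\P[V]^{1/11}\,\E M$, by induction on the number of weights
in $(0,1)$. For the empty family, this is \eqref{eq:attach}.

The case $\P[V]=0$ is trivial. If $\P[V]=1$, each $f$ has at most one endpoint in
$X\cup X'\cup F$, so $w$ is multiplicative on disjoint subsets of this set. Under
a uniform colouring, each vertex is blue with probability at most $1/2$.
Jensen's inequality, applied to the colouring and to $i$, gives
\[
M\ge W\1_\cE\,\big(w(X)^{5/6}w(X')^{5/6}w(F)^{2/3}\big)^{6/5}\ge J.
\]

Otherwise, choose an edge $e$ of weight in $(0,1)$ with an endpoint joined to $K$
by edges of weight one. The subscripts $-$ and $+$ indicate that $e$ is closed or
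open. Put $\bar q=1-q_e$,
\[
s=(\P[V_-]/\P[V])^{1/11}\ge1,\qquad t=(\P[V_+]/\P[V])^{1/11}\le1,
\]
so that $\bar qs^{11}+q_et^{11}=1$. Define $J'_-$ and $M'_-$ by adding $e$ to the
family, with $c_e=s^{-5}$. Then
\[
J_-\le s^5J'_--(s^5-1)J_+,\qquad s^6M'_-\le M_-+(s^6-1)M_+ .
\]
For the first inequality, we always have $J_-\le s^5J'_-$, and on $V_+$ the edge
$e$ touches none of $X,X',F$, so that $J_-=J'_-=J_+$. For the second, consider
one term of $M_-$. Either $e$ touches $U_i$ and the term is divided by $s^6$ in
$M'_-$, or by $(*)$ it is also a term of $M_+$.

Since $\bar qs^5\le1$, the induction hypothesis gives
\begin{align*}
\E J&\le\bar qs^5\,\E J'_-+(1-\bar qs^5)\,\E J_+\\
&\le\P[V]^{1/11}\Big(\bar q\,\E M_-+
\big[\bar q(s^6-1)+(1-\bar qs^5)t\big]\E M_+\Big).
\end{align*}
It remains to bound the bracket by $q_e$, that is, to show that
$\bar qs^5(s-t)\le1-t$. We have
\[
\bar q(s-t)\sum_{i=0}^{10}s^{10-i}t^i=(1-t)\sum_{i=0}^{10}t^i .
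\]
Moreover $\sum_{i=0}^{10}t^i(s^{10-i}-s^5)\ge0$, as one sees by pairing $i$ with
$10-i$ and using $t\le1\le s$. This concludes the proof.
\end{proof}

\begin{coro}\label{cor:chain}
Let $S$ be a skeleton, with $X$ surely meeting $K_0$ and $X'$ surely meeting
$K_j$. Assume that $\P[K_i\lr\cS]\ge1-\delta$ for $0<i<j$. Let $\cE_{i,k}$ be the
event that $X$ meets $K_i$ and another marked cluster meets $K_k$. Then
\[
\E[W]\le2j^\varepsilon\sum_{i<j}\E[W\1_{\cE_{i,i+1}}].
\]
\end{coro}
\begin{proof}
Let $i<l<k$. If $\cE_{i,k}$ occurs and $K_l\lr\cS$, then $\cE_{i,l}$ or
$\cE_{l,k}$ occurs. Since $1-\delta^{1/11}=2^{-\varepsilon}$,
Lemma~\ref{lem:attach} gives
$\E[W\1_{\cE_{i,k}}]\le2^\varepsilon(\E[W\1_{\cE_{i,l}}]+\E[W\1_{\cE_{l,k}}])$.
Bisect $\lceil\log_2j\rceil$ times, starting from $\cE_{0,j}$.
\end{proof}

Summing over the skeletons of $h(x,z)$ proves Lemma~\ref{lem:tri}(b).

\subsection{Exchanging two arms}

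For a path $\gamma$, let $m(\gamma)$ be the probability that its vertex set is
connected to $T$ in the whole network. It does not depend on the weights of the
edges of $\gamma$.

\begin{lemma}\label{lem:erase}
Let $H$ be a subgraph, let $u_H$ be the function $u$ of $H$, and select $\Gamma$
from $y$ to $A$ in $H$. Then
\[
\E\big[m(\Gamma)\,\1\{y\lr A\text{ and }y\lr T\text{ in }H\}\big]
\le C\sqrt{u(y)\,u(A)\,u_H(y)\,u_H(A)}.
\]
\end{lemma}

\begin{proof}
Run a depth-first search from $y$ in $H$, ordering the two forward edges at each
vertex by a fair coin, and stop when $A$ is found. The path found has the law of
$\Gamma$. Given the search, let $M$ be the probability that $\Gamma$ is joined to
$T$ by unrevealed open edges, and let $M_H$ be the same probability within $H$.
Both are zero if $y\nlr A$ in $H$.

\emph{Second moments.} Take two configurations that share the revealed edges and
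are independent elsewhere. Let $\psi$ be the conditional probability that there
are an open path from $y$ to $T$ in the first, and an open path from $A$ to $T$
in the second, with no revealed edge in common. Initially $\psi=u(y)u(A)$.

Revealing an edge $e$ does not increase $\psi$ on average. Indeed, fix all the
other edges, and suppose that the event needs $e$. After the revelation, its
probability is $q_e$ if one of the two paths can avoid $e$, and zero otherwise.
In the former case, its probability was at least $q_e$ before.

At the end, $T$ is joined to $\Gamma$ by unrevealed edges in both configurations
with probability $M^2$. By symmetry, with probability at least $M^2/2$ the first
point of attachment comes no later along $\Gamma$ in the first configuration
than in the second. The two paths then exist. Thus $\E[M^2]\le2u(y)u(A)$, and
likewise $\E[M_H^2]\le2u_H(y)u_H(A)$.

\emph{First moments.} Fix the configuration and $\Gamma=\gamma$, and suppose that
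an open path leads from $\gamma$ to $T$. Let $v$ be its last vertex in the
$H$-cluster of $y$. The edges that follow $v$ are unrevealed.

If $v\notin\gamma$, then $v$ lies in a component $Y$ of this cluster minus the
vertices of $\gamma$. The search does not enter $Y$ if $Y$ meets $A$. Nor can it
enter $Y$ before the last vertex of $\gamma$ attached to $Y$, since it would then
reach $A$ without backtracking. If $Y$ avoids $A$, the coin at this last vertex
has no effect on the event $\Gamma=\gamma$. So with probability at least $1/2$
the search never enters $Y$, and then $v$ is joined to $\gamma$ by unrevealed
open edges.

Consequently $\E[M\mid\Gamma]\ge\frac12\P[\Gamma\lr T\mid\Gamma]$, and likewise
$\E[M_H\mid\Gamma]\ge\frac12\P[y\lr T\text{ in }H\mid\Gamma]$. By
\eqref{eq:select} and the second case of Lemma~\ref{lem:attach} with $K=T$,
\[
\P[\Gamma\lr T\mid\Gamma]\ge1-(1-m(\Gamma))^{1/11}\ge m(\Gamma)/11.
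\]
The left-hand side of the lemma is therefore at most
$44\,\E\big[\E[M\mid\Gamma]\,\E[M_H\mid\Gamma]\big]$. We conclude by the
Cauchy--Schwarz inequality.
\end{proof}

Put $\eta=(1-2^{-1/11})/4$. We say that $y$ is \textbf{separated} from a set
$\Lambda$ if $\P[y\lr T,\ y\lr\Lambda]\le\eta\,u(y)$. The next lemma contains
Lemma~\ref{lem:tri}(a).

\begin{lemma}\label{lem:exchange}
Assume either that $A$ and $B$ are singletons, or that $u(A\cup B)\le1/2$ and $y$
is separated from $A\cup B$. Then
\[
u(y)\,h(A,B)\le C\,\big[u(A)\,h(y,B)+u(B)\,h(A,y)\big].
\]
\end{lemma}

\begin{proof}
We may assume that $u(y)>0$ and $y\notin A\cup B$. Order the simple paths from
$y$ to $A$ by nondecreasing $m$, and let $\pi^*$ be the first open one. Fix a
skeleton $S$. Let $\cE_A$ be the event that $\pi^*$ exists and meets $\gamma$,
and define $\cE_B$ symmetrically. Let $\cE_0$ be the event that $y$ lies in a
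marked cluster other than $X$ and $X'$. If $y\lr\cS$, one of these three events
occurs, unless an open path avoiding $S$ joins $y$ to $A\cup B$. This exception
is impossible for singletons.

Explore from $y$ up to level $1/2$ for $\{y\lr\cS\}$, doing nothing if this level
is exceeded at the start. No edge of $S$ is modified. Let $q$ denote the final
weights, and let $M=\P_q[y\lr T]$. Then $M$ has mean $u(y)$, and it vanishes if
the exploration is exhausted. Otherwise, \eqref{eq:dom} and
Lemma~\ref{lem:attach} give
\[
\E_q[W]\ge\tfrac12\E[W],\qquad\E_q[W\1_{y\lr\cS}]\ge4\eta\,\E_q[W].
\]

In the separated case, let $\xi=\P_q[y\lr A\cup B]$. By the Harris inequality,
the exception contributes at most $\xi\,\E_q[W]$, and $\E[M\xi]\le\eta\,u(y)$.
Thus $\E[M\1_{\xi\le2\eta}]\ge u(y)/2$. In both cases,
\begin{equation}\label{eq:three}
u(y)\,\E[W]\le C\,\E\Big[M\,
\E_q\big[W(\1_{\cE_0}+\1_{\cE_A}+\1_{\cE_B})\big]\Big].
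\end{equation}
We multiply by $\mu_S$ and sum over $S$. As $M\le1$, the term $\cE_0$ contributes
at most $\nu(A)h(y,B)\le2u(A)h(y,B)$.

For $\cE_A$, fix a path $\pi$ that meets $\gamma$. Let $m_q(\pi)$ be $m(\pi)$
computed with the weights $q$, so that $M\le m_q(\pi)$. The product
$m_q(\pi)\,\E_q[W\1_{\pi^*=\pi}]$ is affine in the weight of each edge of $\pi$.
In the weight of any other edge, it is the product of a nondecreasing and a
nonincreasing affine function, hence concave. So it is a supermartingale along
the exploration, and
\[
\E\big[M\,\E_q[W\1_{\cE_A}]\big]\le\E[W\1_{\cE_A}m(\pi^*)].
\]
On $\cE_A$ we have $X=\cC_y$. We use \eqref{eq:skel} and condition on $X'$. Let
$H$ be the subgraph obtained by deleting $X'$. Since $m(\pi^*)\le m(\Gamma)$,
Lemma~\ref{lem:erase} bounds the contribution of $\cE_A$ by
\[
C\sqrt{u(y)u(A)}\;\E\sum_{X'}\sqrt{u_H(y)u_H(A)}
\le C\sqrt{u(y)\,u(A)\,h(y,B)\,h(A,B)},
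\]
where $X'$ ranges over the marked clusters meeting $B$. The term $\cE_B$ is
symmetric. Write $I$ for the left-hand side of the lemma and $I'$ for the bracket
on its right. We have shown that $I\le C(I'+\sqrt{II'})$, which gives
$I\le CI'$.
\end{proof}

\section{Proof of Lemma~\ref{lem:low}}\label{sec:low}

\subsection{Hypotheses and notation}

We assume the hypotheses of Lemma~\ref{lem:low}. In particular, \eqref{eq:doub}
holds for $s\ge n^a$. Let $\mathsf H(r)$ be the value of $h(B(r),B(r))$ when only
the green vertices outside $B(100r)$ count as marks. The clusters that it counts
cross the annulus between radii $r$ and $100r$.

To apply Section~\ref{sec:tri}, we work in a very large ball of $G$, reduced to
degree three, and let its radius tend to infinity at the end. Our hypotheses will
leave room for this approximation.

\subsection{Sketch of proof}

The ratio $\mathsf H(r)/|B(r)|$ measures the density of places where two long
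marked clusters are within distance of order $r$. We show that it doubles when we
pass to a smaller scale, provided that $u(B(r))$ is almost constant around this
scale. As $\theta\le u\le1$, this is the case at most scales. The density at
scale one is small by Lemma~\ref{lem:akn}, so it is much smaller still at large
scales.

Fix a skeleton. If all the small balls around it connect to $\cS$ with a
probability bounded below, then we find a long interface between $X$ and other
marked clusters. If not, a typical marked cluster visits all the small balls
before it touches the skeleton. We then exchange it with one of the two
clusters, and it comes close to the other one in many places.

\subsection{Probabilistic setting: pivotal edges}

This subsection concerns an arbitrary network of degree at most three. Fix sets
$K\subset\Lambda$ and a family $\cK$ of subsets of $\Lambda$, possibly empty.

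On $\{K\lr T\}$, the pivotal edges for this event are linearly ordered from $K$
to $T$. The \textbf{near side} $Y$ of a pivotal edge $e$ is the set of vertices
connected to $K$ when $e$ is closed. Let $v$ be the endpoint of $e$ outside $Y$.
We call $e$ \textbf{admissible} if
\begin{itemize}
\item $v$ is separated from $\Lambda\setminus Y$ in the network with $Y$ deleted;
\item the open component of $Y$ that contains the other endpoint of $e$ meets
every member of $\cK$.
\end{itemize}
For $\cS\supset T$, let $\cA(\cS)$ be the event that some admissible edge has its
near side disjoint from $\cS$. The first admissible edge then has this property
too.

\begin{lemma}\label{lem:piv}
For each $\delta'>0$ there is $C'$ such that, if $\P[K\lr\cS]\le1-\delta'$, then
\[
\P[\cA(\cS)]\ge\tfrac{\delta'}2\,u(K)-\zeta-C'u(\Lambda)\,g.
\]
Here $\zeta$ is the probability that $K\lr T$ while some member of $\cK$ is not
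connected to $T$, and $g$ is the probability that $K$ and all the members of
$\cK$ are connected to $\cS$.
\end{lemma}

\begin{proof}
Let $u=u(\Lambda)$ and $C'=2(1+1/\eta)/\delta'$. As $g\ge u(K)-\zeta$, we may
assume that $0<C'u<1$. Take the vertices $y\in K$ in turn, and explore from $y$
up to level $C'u$ for $\{y\lr T\}$. Stop as soon as this level is reached, and
let $R$ be the set then joined to $y$ by edges of weight one. Sample the
configuration from the final weights; its law is $\P$.

On $\{K\lr T\}$ we do stop, and $\P[\text{stop}]\le u(K)/(C'u)$. Given the
exploration, $\Lambda$ is connected to $T$ off $R$ with probability at most $u$.
Hence
\begin{equation}\label{eq:off}
\P[\text{stop},\ \Lambda\lr T\text{ off }R]\le u(K)/C'.
\end{equation}
Discard this event and the one defining $\zeta$. On what remains of
$\{K\lr T\}$, we have $R\lr T$. Moreover, each member of $\cK$ meets $R$, or is
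joined to $R$ through a cluster off $R$ that contains no target. We call these
connections \emph{links}.

Let $e$ be the first pivotal edge for $R\lr T$, if there is one. It is pivotal
for $K\lr T$. Let $Y$ be its near side, and let $Y_0$ be the open component of
$Y$ that contains $R$. The links lie in $Y_0$. So $\cA(\cS)$ occurs unless one of
the following three things happens.

\emph{There is no such $e$, or $Y_0$ meets $\cS$.} By Menger's theorem, there are
two edge-disjoint open paths from $R$ to $T$ in the first case, and from $R$ to
the near endpoint of $e$ in the second. In the second case, follow an open path
of $Y_0$ from $\cS$ until it meets $R$ or one of the two paths. Either way, $R$
is connected to $\cS$ and to all the members of $\cK$, disjointly from a
connection between $R$ and $T$. By the BK inequality for the final weights, this
has probability at most $C'ug$.

\emph{The set $Y\setminus Y_0$ meets $\cS$.} Then $\{K\lr\cS\}\circ\{K\lr T\}$
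occurs, which has probability at most $(1-\delta')u(K)$.

\emph{The vertex $v$ is not separated from $\Lambda\setminus Y$.} Fix the
exploration, $e$, $Y$ and the edges inside $Y$. The edges off $Y$ have their
original weights. Off $Y$, the event $\{v\lr T\}$ is at most $1/\eta$ times as
likely as $\{v\lr T,\ v\lr\Lambda\}$. Sum over the possible $(Y,e)$, which
correspond to disjoint events. By \eqref{eq:off}, this case has probability at
most $u(K)/(\eta C')$.

Adding these bounds proves the lemma.
\end{proof}

Let $N_A$ be the number of marked clusters that meet $A$ and do not contain the
first admissible edge. We set $N_A=0$ if there is no admissible edge.

\begin{lemma}\label{lem:switch}
If $A,B\subset\Lambda$ and $u(\Lambda)\le1/2$, then the skeletons of $h(A,B)$
satisfy
\[
\sum_Sh_S\,\P[\cA(\cS)]\le C\,u(\Lambda)\,\E[N_A+N_B].
\]
\end{lemma}

\begin{proof}
Consider a possible value $(Y,e)$ of the first admissible edge and its near side,
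including the states of the edges inside $Y$. A superscript $Y$ refers to the
network with $Y$ deleted. Whether an earlier pivotal edge is admissible is
determined by these data. So this value occurs with probability
$\varpi(Y,e)\,u^Y(v)$, where $\varpi(Y,e)$ concerns only the edges that touch
$Y$. Since $W$ is decreasing, and by Lemma~\ref{lem:exchange},
\[
u^Y(v)\sum_{S:\,S\cap Y=\emptyset}h_S\le u^Y(v)\,h^Y(A,B)
\le Cu(\Lambda)\big[h^Y(v,B)+h^Y(A,v)\big].
\]
Multiply by $\varpi(Y,e)$ and sum over $(Y,e)$.
\end{proof}

\begin{coro}\label{cor:sets}
For all $A,B,K\subset\Lambda$ with $u(K)>0$,
\[
h(A,B)\le C\,(1+\nu(\Lambda))\,\frac{u(\Lambda)}{u(K)}\,
\big[h(K,B)+h(A,K)\big].
\]
\end{coro}
\begin{proof}
Let $c_*\le1/2$ be a small constant, and consider first the skeletons with
$\P[K\lr\cS]\ge c_*u(K)/u(\Lambda)$. For these, Lemma~\ref{lem:attach} gives
$\E[W\1_{K\lr\cS}]\ge c\,\E[W]\,u(K)/u(\Lambda)$. On $\{K\lr\cS\}$, the set $K$
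meets $X$, $X'$ or a third marked cluster. By \eqref{eq:skel}, these cases
contribute at most $h(K,B)$, $h(A,K)$ and $\nu(\Lambda)h(K,B)$ respectively.

If some other skeleton exists, then $u(\Lambda)<c_*$, because
$\P[K\lr\cS]\ge u(K)$. For such skeletons, Lemma~\ref{lem:piv} with
$\cK=\emptyset$ and $\delta'=1/2$ gives $\P[\cA(\cS)]\ge u(K)/8$. Apply
Lemma~\ref{lem:switch}, noting that $\E[N_A+N_B]\le h(A,K)+h(K,B)$.
\end{proof}

\subsection{Geometric setting: seeds and corridors}

We return to $G$. Let $2n^a\le s\le r$, and mark only with the green vertices
outside $B(100r)$. Let $\cN_s$ be a maximal subset of $B(10r)$ whose points are
at mutual distances greater than $s$. The balls $B(w,s)$, $w\in\cN_s$, are the
\textbf{seeds} of radius $s$. They cover $B(10r)$, and \eqref{eq:doub} gives
\begin{equation}\label{eq:net}
|\cN_s|\le C|B(r)|/|B(4s)|\le C(r/s)^d.
\end{equation}
A \textbf{corridor} is a sequence of distinct seeds whose consecutive centres are
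within distance $3s$.

\begin{lemma}\label{lem:routes}
Let $\gamma$ and $\gamma'$ be two paths from $B(r)$ to the complement of $B(2r)$.
There are at least $c(r/s)^{2\chi}$ corridors, no two with a common seed, from a
seed meeting $\gamma$ to a seed meeting $\gamma'$.
\end{lemma}

\begin{proof}
We follow the isoperimetric argument of Coulhon and Saloff-Coste \cite{csc}. Let
$\Pi\subset\cN_s$ meet all such corridors, and put $f=|\Pi|+1$. The set $\Pi$ is
nonempty, because $B(10r)$ is connected. By Menger's theorem, it suffices to show
that $f^{2d+1}\ge cr/s$. We may assume that $f\le r/(100s)$.

Assign each vertex of $B(10r)$ to a nearest point of $\cN_s$. Let $U$ be the set
of vertices whose seed can be reached from $\gamma$ by a corridor avoiding $\Pi$.
Let $\partial$ be the $2s$-neighbourhood of $\Pi$. If two vertices of $B(10r)$
are within distance $s$ and exactly one is in $U$, then both are in $\partial$.

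Put $t=r/(8f)$. Each of $\gamma$ and $\gamma'$ has a vertex in $B(2r)$ at
distance at least $2t$ from $\Pi$. The balls $B_1$ and $B_2$ of radius $t$ around
these vertices satisfy $B_1\subset U$ and $B_2\cap U=\emptyset$.

From any vertex $x$, follow a uniform geodesic to a uniform point of $B(x,5r)$,
and record its positions at times $0,s,2s,\dots$ (rounding $s$ down), including
its endpoint. If $x\in B_1$ and the endpoint is in $B_2$, a recorded position
lies in $\partial$. By mass transport, the kernel that sends $x$ to its $i$-th
recorded position is doubly stochastic. Hence
\[
\frac{|B(t)|^2}{|B(5r)|}\le C\,\frac rs\,|\partial|\le C\,\frac rs\,f\,|B(s)|.
\]
The left-hand side is at least $cf^{-2d}|B(r)|$ by \eqref{eq:doub}, and
$|B(r)|\ge c(r/s)^2|B(s)|$ by \eqref{eq:quad}.
\end{proof}

Let $S$ be a skeleton of $\mathsf H(r)$. Let $D_s$ be the number of $w\in\cN_s$
such that $B(w,4s)$ meets both $X$ and another marked cluster.

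\begin{lemma}\label{lem:count}
\begin{enumerate}[(a)]
\item If $\P[K\lr\cS]\ge1-\delta$ for each seed $K$ of radius $s$, then
$\E[WD_s]\ge c(r/s)^\chi\,\E[W]$.
\item If these seeds are all connected to $\cS$ simultaneously with probability
at least $g_0>0$, the same holds with $c$ depending on $g_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), apply Corollary~\ref{cor:chain} to each corridor of
Lemma~\ref{lem:routes}, repeating the seed if there is only one. By
\eqref{eq:net}, the factor $2j^\varepsilon$ is at most $C(r/s)^\chi$. This
argument is valid for arbitrary weights.

For (b), let $g(q)$ be the $\P_q$-probability that all the seeds are connected to
$\cS$. We proceed in rounds. While some seed $K$ has
$\P_q[K\lr\cS]<1-\delta$, explore from it up to level $1-\delta/2$ for
$\{K\lr\cS\}$. This level is reached with probability at most $1-\delta/2$, and
otherwise $g$ vanishes.

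Call the round successful if $g$ is multiplied by at least $1+\delta/4$, and give
up if it is not. Since $g$ is a martingale bounded by one, a round is successful
with probability at least $\delta g_0/4$. The number of successful rounds is at
most a constant $k_0=k_0(g_0)$. So with probability at least
$(\delta g_0/4)^{k_0}$, we arrive at weights $q$ that satisfy the hypothesis
of (a).

Let $K^*$ be the union of the seeds explored so far. Each successful round
multiplies $\P_q[K^*\nlr\cS]$ by at least $\delta/2$. Indeed, let $R$ be the set
joined to the new seed $K$ by edges of weight one. It suffices that $K\nlr\cS$
and that the earlier seeds are not connected to $\cS$ off $R$. These are
decreasing events, and the round has not modified the edges off $R$.

By \eqref{eq:dom}, the final weights satisfy
$\E_q[W]\ge(\delta/2)^{k_0}\E[W]$. Apply (a) to them and take expectations.
\end{proof}

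\subsection{Passing from one scale to the next}

For integers $\ell\ge100$ and $m\ge2$, put
\[
r_k=8\ell^k\lceil n^a\rceil,\qquad F_k=\frac{\mathsf H(r_k)}{|B(r_k)|},\qquad
u_k=u(B(r_k)),\qquad \tau_k=\frac{u_{k+1}}{u_{k-m-1}},
\]
where $u_k$ is computed with all the green vertices.

\begin{lemma}\label{lem:scale}
There are absolute constants $\ell$, $m$ and $\sigma\in(0,\delta/4)$ such that the
following holds whenever $k>m$ and $\lambda|B(100r_k)|\le\sigma\theta$.
\begin{enumerate}[(a)]
\item If $\tau_k\le1+\sigma$ and $u_{k+1}\le1-\delta/2$, then
$F_k\le\frac12\max(F_{k-1},F_{k-m})$.
\item In all cases,
$F_k\le\big[C\tau_k\big(1+\nu(B(r_{k+1}))\big)\big]^CF_{k-1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $r=r_k$, $\Lambda=B(20r)$ and $L=\ell^m$. We mark only with the green
vertices outside $B(100r)$, which lowers each value of $u$ by at most
$\sigma\theta$. Call a seed \emph{big} if its radius is $r/(4\ell)$, and
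\emph{small} if its radius is $r/(4L)$. For $w\in B(10r)$ and $r'\le r/2$, the
present marks all lie outside $B(w,100r')$. Hence
$h(B(w,r'),B(w,r'))\le\mathsf H(r')$.

\emph{Proof of (a).} Until $\ell$ and $m$ are chosen, the constants do not depend
on them. Each seed $K$ satisfies $u(K)\ge(1-4\sigma)u(\Lambda)$. If $\sigma$ is
small in terms of $L$, then $u(K)\ge u(\Lambda)/2$, and the probability that
$\Lambda\lr T$ while some small seed is not connected to $T$ is at most
$\delta u(\Lambda)/16$.

Let $C'$ be given by Lemma~\ref{lem:piv} for $\delta'=\delta$, and put
$g_0=\delta/(16C')$. Split the skeletons of $\mathsf H(r)$ into three classes:
\begin{enumerate}[1.]
\item those for which $\P[K\lr\cS]\ge1-\delta$ for each big seed $K$;
\item the other ones for which all the small seeds are connected to $\cS$
simultaneously with probability at least $g_0$;
\item all the remaining ones.
\end{enumerate}
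Let $\Sigma_i$ be the sum of $h_S$ over class $i$.

Given two clusters, the expected number of further marked clusters meeting
$B(r)$ is at most $\nu(B(r))\le2/\delta$. So \eqref{eq:skel} gives
$\sum_S\mu_S\E[WD_s]\le C|\cN_s|\mathsf H(4s)$ for both seed radii. By
Lemma~\ref{lem:count} and \eqref{eq:net},
\[
\Sigma_1\le C\ell^{-\chi}|B(r)|F_{k-1},\qquad
\Sigma_2\le CL^{-\chi}|B(r)|F_{k-m}.
\]

Suppose that the third class is not empty. Then $u(\Lambda)\le2g_0\le1/2$, since
all the small seeds are connected to $T$ with probability at least
$u(\Lambda)/2$. Each skeleton of this class has a big seed $K$ with
$\P[K\lr\cS]<1-\delta$. Fix $K$, and let $\cK$ be the family of small seeds. For
the skeletons associated with $K$, Lemma~\ref{lem:piv} gives
$\P[\cA(\cS)]\ge\delta u(\Lambda)/8$. By Lemma~\ref{lem:switch}, their total
weight is at most $C\,\E[N_{B(r)}]$.

The cluster of an admissible edge is marked and meets every small seed. Each
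cluster counted by $N_{B(r)}$ crosses the annulus between radii $r$ and $2r$, so
it meets at least $cL$ small seeds. Therefore
$cL\,\E[N_{B(r)}]\le|\cN_{r/(4L)}|\,\mathsf H(r/L)$. Summing over the big seeds,
\[
\Sigma_3\le C\ell^dL^{-1}|B(r)|F_{k-m}.
\]
Choose $\ell$, then $m$, so that the three coefficients $C\ell^{-\chi}$,
$CL^{-\chi}$ and $C\ell^dL^{-1}$ are at most $1/6$. Then choose $\sigma$.

\emph{Proof of (b).} Cover $B(r)$ by big seeds. Then $\mathsf H(r)$ is at most a
sum of a bounded number of terms $h(K,K')$. Bisect a geodesic between the centres
of $K$ and $K'$, and apply Corollary~\ref{cor:sets} with the ball of radius
$r/(4\ell)$ around the midpoint. This costs a factor
$C\tau_k(1+\nu(B(r_{k+1})))$. After a bounded number of bisections, the two balls
lie in a common ball of radius $r/\ell$.
\end{proof}

\subsection{Conclusion}

The constants $\ell$, $m$ and $\sigma$ are now fixed. We choose $\beta$ small,
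then $a\le\beta$ small. Let $r$ be the least integer with
$|B(r)|\ge n^{1+\beta}$, and put $\bar r=rn^{-3\beta}$. By \eqref{eq:quad} and
\eqref{eq:doub},
\[
|B(r)|\le Cn^{1+\beta},\qquad|B(\bar r)|\le Cn^{1-5\beta},\qquad
\bar r/r_0\ge n^{1/(2d)}.
\]
Fix $x,z\in B(r)$ and a geodesic between them. Let $\Delta$ be the set of
vertices within distance $200\ell\bar r$ of this geodesic. Then
$|\Delta|\le C(r/\bar r)|B(\bar r)|\le Cn^{1-2\beta}$, so that
\begin{equation}\label{eq:tube}
\lambda|\Delta|\le n^{-3\beta/2}\le\sigma\theta.
\end{equation}
Let $h^\Delta$ be the function $h$ when only the green vertices outside $\Delta$
count as marks.

Let $j$ be the first index such that $u_j>1-\delta/2$ or $r_{j+1}>\bar r$. By
\eqref{eq:tube}, Lemma~\ref{lem:scale} applies for $m<k\le j+1$. For these $k$ we
have $\nu(B(r_{k+1}))\le C$, because this ball is covered by a bounded number of
balls of radius $r_{j-1}$. The product of the $\tau_k$ is at most
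$\theta^{-(m+2)}$. Hence the hypothesis of part (a) fails for at most
$3+C\log(1/\theta)$ of these indices.

Descend from $j+1$ to an index at most $m$, using part (a) whenever possible and
part (b) otherwise. By \eqref{eq:poly} and a union bound, $F_k\le n^{Ca}h_1$ for
$k\le m$. We obtain
\[
F_{j+1}\le C\,2^{-j/m}\,\theta^{-C}n^{Ca}h_1\le(r_j/r_0)^{-c}\,n^{-1+Ca}.
\]

Let $x'$ and $z'$ be vertices of the geodesic at distance at most $\bar r$. We
claim that
\[
h^\Delta(x',z')\le C(\bar r/r_j)^{5/4}\,\mathsf H(r_{j+1}).
\]
If $r_{j+1}>\bar r$, both vertices lie in a ball of radius $r_{j+1}$, and the
claim is clear. Otherwise $u_j>1-\delta/2$. The claim then follows from
\eqref{eq:tube} and Lemma~\ref{lem:tri}(b), applied to balls of radius $r_j$
spaced $r_j$ apart along the geodesic.

By \eqref{eq:quad} and \eqref{eq:doub}, we have
$|B(r_{j+1})|\le C(r_j/\bar r)^2|B(\bar r)|$. Therefore
\[
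h^\Delta(x',z')\le C\,|B(\bar r)|\,(\bar r/r_0)^{-c}\,n^{-1+Ca}\le n^{-c_1},
\]
where $c_1>0$ does not depend on $\beta$ or $a$, provided that $a$ is small.

By \eqref{eq:tube}, every vertex is connected to a green vertex outside $\Delta$
with probability between $\theta/2$ and $\theta$. We can thus apply
Lemma~\ref{lem:tri}(a) at a constant cost per bisection. After
$3\beta\log_2n+O(1)$ bisections, we get $h^\Delta(x,z)\le Cn^{C\beta-c_1}$.
Finally, for $\beta$ small and $n$ large,
\[
h(x,z)\le h^\Delta(x,z)+\lambda|\Delta|\le n^{-\beta}.
\]
This proves Lemma~\ref{lem:low}.\qed

\begin{thebibliography}{99}\small
\bibitem{akn} M.~Aizenman, H.~Kesten and C.~M.~Newman. Uniqueness of the infinite
cluster and continuity of connectivity functions for short and long range
percolation. \emph{Comm. Math. Phys.} 111 (1987).
\bibitem{bnp} I.~Benjamini, A.~Nachmias and Y.~Peres. Is the critical percolation
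probability local? \emph{Probab. Theory Related Fields} 149 (2011).
\bibitem{cmt} D.~Contreras, S.~Martineau and V.~Tassion. Locality of percolation
for graphs with polynomial growth. \emph{Electron. Commun. Probab.} 28 (2023).
\bibitem{csc} T.~Coulhon and L.~Saloff-Coste. Isop\'erim\'etrie pour les groupes
et les vari\'et\'es. \emph{Rev. Mat. Iberoamericana} 9 (1993).
\bibitem{derst} S.~Diskin, P.~Easo, R.~R.~Radhakrishnan, B.~Sudakov and
V.~Tassion. Supercritical sharpness of percolation. arXiv:2603.03257.
\bibitem{dkt} H.~Duminil-Copin, G.~Kozma and V.~Tassion. Upper bounds on the
percolation correlation length. In \emph{In and Out of Equilibrium 3},
Birkh\"auser (2021).
\bibitem{dct} H.~Duminil-Copin and V.~Tassion. A new proof of the sharpness of
the phase transition for Bernoulli percolation and the Ising model. \emph{Comm.
Math. Phys.} 343 (2016).
\bibitem{eh} P.~Easo and T.~Hutchcroft. The critical percolation probability is
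local. arXiv:2310.10983.
\bibitem{feng} Y.~Feng. Polynomial decay of the one-arm probability for critical
percolation in dimensions three and higher. arXiv:2612.24674.
\bibitem{gla} N.~Gladkov. Percolation inequalities and decision trees. Preprint
(2024).
\bibitem{gm} G.~R.~Grimmett and J.~M.~Marstrand. The supercritical phase of
percolation is well behaved. \emph{Proc. Roy. Soc. London Ser. A} 430 (1990).
\bibitem{ghl} C.~Gu, T.~Hutchcroft and X.~Li. Diffusivity and metric exponents
for slightly supercritical percolation in high dimensions. arXiv:2611.30115.
\bibitem{hut} T.~Hutchcroft. Locality of the critical probability for transitive
graphs of exponential growth. \emph{Ann. Probab.} 48 (2020).
\bibitem{lp} R.~Lyons and Y.~Peres. \emph{Probability on Trees and Networks}.
Cambridge University Press (2016).
\bibitem{mt} S.~Martineau and V.~Tassion. Locality of percolation for abelian
Cayley graphs. \emph{Ann. Probab.} 45 (2017); arXiv:1312.1946.
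\bibitem{tt} R.~Tessera and M.~Tointon. Balls in groups: volume, structure and
growth. arXiv:2403.02485.
\bibitem{wy} W.~Wu and S.~Yang. A new proof for $\theta(p_c)=0$.
arXiv:2612.32129.
\end{thebibliography}

\end{document}
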